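\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\B}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fuc}{(F_{\mathcal{E}_{uc}})}
\newcommand{\St}{\operatorname{St}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\disp}{\operatorname{disp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Banach fixed point property for Steinberg groups]{Banach fixed point property for Steinberg groups over finitely generated rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Phi$ be a classical reduced irreducible root system of rank at least $2$, and let $R$ be a finitely generated ring, commutative unless $\Phi=A_n$. We prove that the Steinberg group $\St_\Phi(R)$ fixes a point whenever it acts isometrically on a uniformly convex Banach space. This removes both restrictions from a theorem of Oppenheim, which requires $R$ to be commutative and $\Phi\neq C_2$.

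The proof rests on an inequality for abelian groups generated by the values of a bi-additive map, with a constant that does not depend on the groups. In large rank, the same inequality gives fixed points on all reflexive spaces of non-trivial type.

As an application, the groups $\SL_n(\F_q)$, $n\geq 3$, have Cayley graphs that form a single family of super-expanders. This confirms a conjecture of Mimura.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group and $\B$ a real Banach space. One says that $\Gamma$ has \emph{property $(F_\B)$} when each action of $\Gamma$ on $\B$ by affine isometries fixes a point, and \emph{property $(F_{\mathcal E})$} when this is so for all spaces in a class $\mathcal E$. For countable groups and the class of Hilbert spaces, this is Kazhdan's property (T). Our subject is the much larger class $\mathcal E_{uc}$ of \emph{uniformly convex} spaces. These are the spaces with a function $\delta>0$ such that any two unit vectors at distance at least $\epsilon$ have a midpoint of norm at most $1-\delta(\epsilon)$.

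Bader, Furman, Gelander and Monod \cite{BFGM} conjectured that higher rank algebraic groups and their lattices have property $\Fuc$. Lafforgue \cite{Laf08,Laf09} and Liao \cite{Liao} proved this over non-Archimedean fields. The real case is due to Oppenheim \cite{OppSL} for $\SL_n$, $n\geq4$, and to de Laat and de la Salle \cite{dLdlS} in general.

Over general rings, the model result is the theorem of Ershov and Jaikin-Zapirain \cite{EJZ} and of Ershov, Jaikin-Zapirain and Kassabov \cite{EJZK}. It gives property (T) for the Steinberg group $\St_\Phi(R)$ and the elementary Chevalley group $\EL_\Phi(R)$ in every rank $\geq2$, and in type $A_n$ it allows non-commutative rings. Oppenheim \cite{Opp} strengthened the conclusion to property $\Fuc$, provided that $R$ is commutative and $\Phi\neq C_2$. To our knowledge, the two remaining cases were open. We settle both:

\begin{theorem}\label{main}
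Let $\Phi$ be a classical reduced irreducible root system of rank $\geq2$. Let $R$ be a finitely generated unital ring, assumed to be commutative if $\Phi$ is not of type $A_n$. Then $\St_\Phi(R)$ and $\EL_\Phi(R)$ have property $\Fuc$.
\end{theorem}

For example, the theorem applies to $\EL_3(\Z\langle t_1,\dots,t_m\rangle)$, where the variables do not commute, and to $\EL_{C_2}(\Z[t_1,\dots,t_m])$. Its hypotheses cannot be weakened even for Hilbert spaces: $\SL_2(\Z)$ does not have property (T), and if $R$ is countable but not finitely generated, then neither is $\EL_\Phi(R)$.

\subsection{Relative property $\Fuc$}

A pair $(\Gamma,K)$ with $K<\Gamma$ has \emph{relative property $\Fuc$} if $K$ fixes a point in each affine isometric action of $\Gamma$ on a uniformly convex space. The synthesis theorems of Mimura \cite{Mim} and Oppenheim \cite{Opp} reduce Theorem \ref{main} to the following statement about the root subgroups $K_\alpha$.

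\begin{theorem}\label{relative}
Let $R$ be a finitely generated unital ring. Assume that $\Phi=A_2$, or that $\Phi=C_2$ and $R$ is commutative. Then $(\St_\Phi(R),K_\alpha)$ has relative property $\Fuc$ for every $\alpha\in\Phi$.
\end{theorem}

We use the scheme introduced in \cite{OppSL} and developed in \cite{dLdlS,Opp}. One averages over larger and larger parts of the root subgroups, taken in their cyclic order, and shows that the averages converge. In \cite{Opp}, monomials are treated one at a time and orbits are estimated by word length. Both steps cost a polynomial in the degree $d$. Over a free ring both costs are exponential in $d$, while uniform convexity gains only $r^d$ for some $r$ close to $1$. We replace these steps by two new arguments.

The first is Lemma \ref{bilinear}. If an abelian group $Z$ is generated by the values of a bi-additive map, then a vector that is almost fixed by these values is close to a $Z$-fixed vector. The constant depends only on the Banach space, however many values are needed to express an element of $Z$. This lets us treat all monomials of a given degree at once.

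The second is Proposition \ref{growthA}. The displacement of a point by root elements of degree at most $d$ is subexponential in $d$, although their word length can be exponential.

For $C_2$, the difficulty is that the commutator of two short root elements carries a factor $2$, which may vanish in $R$. Our estimates in Proposition \ref{C2estimate} therefore draw their contraction from commutators of a long and a short root.

\subsection{Spaces of non-trivial type}

Uniformly convex spaces are reflexive and have non-trivial Rademacher type, and it is natural to ask whether Theorem \ref{main} holds for all spaces of non-trivial type. For $\SL_3(\Z)$, this was proved very recently by Yao \cite{Yao}. We do not settle this question, but we prove the following in large rank.

\begin{theorem}\label{type}
For every $\sigma\in(1,2]$ and $T\geq1$ there is $n_0$ with the following property. Let $n\geq n_0$, let $R$ be a finitely generated unital ring, and let $\B$ have type $\sigma$ with constant $T$. If $\B$ is reflexive or $R$ has positive characteristic, then $\St_n(R)$ has property $(F_\B)$.
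\end{theorem}

Earlier results in this direction, under stronger geometric assumptions on $\B$, appear in \cite{OppRob} for Steinberg groups over algebras over large finite fields, and in \cite{dLMdlS} for Lie groups of large rank.

\subsection{Super-expanders}

Kassabov \cite{Kas} used non-commutative rings to build expanders from special linear groups of unbounded rank. Theorem \ref{main} shows that this construction gives super-expanders (see \S\ref{sec:exp} for the definition).

\begin{theorem}\label{expanders}
Consider the groups $\SL_n(\F_q)$, for all $n\geq3$ and all prime powers $q$, together with the finite simple groups of Lie type of rank $\geq2$. These groups have generating sets of bounded size whose Cayley graphs form a super-expander family.
\end{theorem}

This proves parts (1) and (2) of Mimura's unbounded rank super-expanders conjecture \cite[Conjecture 1.7]{Mim}. Part (3), which asks for a common cover with property $\Fuc$ of the simple groups of Lie type of rank $\geq3$, is not addressed here.

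\medskip
\noindent\textbf{Structure of this paper.}
We collect background in \S\ref{sec:prelim}. The estimates for nilpotent groups are in \S\ref{sec:nil}, and the bounds on orbit growth are in \S\ref{sec:growth}. We combine them in \S\ref{sec:rel} to prove Theorem \ref{relative}. Theorems \ref{main}, \ref{type} and \ref{expanders} are proved in \S\ref{sec:main}, \S\ref{sec:type} and \S\ref{sec:exp}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
Rings are associative and unital, and $[g,h]=g^{-1}h^{-1}gh$. A Banach space $\B$ has \emph{type $\sigma\in(1,2]$ with constant $T$} if, for all $v_1,\dots,v_k\in\B$,
\[
2^{-k}\sum_{\varepsilon\in\{0,1\}^k}\Big\|\sum_{j=1}^k(-1)^{\varepsilon_j}v_j\Big\|\leq T\Big(\sum_{j=1}^k\|v_j\|^\sigma\Big)^{1/\sigma}.
\]
The right side is at most $k\tau(k)\max_j\|v_j\|$, where $\tau(k)=Tk^{1/\sigma-1}$ tends to $0$. A space has \emph{non-trivial type} if this holds for some $\sigma$ and $T$. Uniformly convex spaces have non-trivial type \cite{Pis75}.

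\subsection{Averaging projections}
Let $\rho$ be an affine isometric action of $\Gamma$ on $\B$, with linear part $\pi$. The function $g\mapsto\|\rho(g)\xi-\xi\|$ is symmetric and subadditive. For $H<\Gamma$ put
\[
\disp_H(\xi)=\sup_{h\in H}\|\rho(h)\xi-\xi\|,\qquad \disp^\pi_H(v)=\sup_{h\in H}\|\pi(h)v-v\|.
\]
We call $H$ \emph{bounded} if $\disp_H$ is finite.

Let $H$ be amenable, with a two-sided invariant mean $\mu$, and assume that $\B$ is reflexive or $H$ is finite. Every bounded map $f:H\to\B$ then has a weak integral $\int f\,d\mu\in\B$. This integral lies in the closed convex hull of $f(H)$ and commutes with continuous affine maps. We set
\[
Q_Hv=\int\pi(h)v\,d\mu(h)\qquad\text{and, if $H$ is bounded,}\qquad P_H\xi=\int\rho(h)\xi\,d\mu(h).
\]
Thus $Q_H$ is a linear contraction, and $P_H\xi-P_H\eta=Q_H(\xi-\eta)$. The next lemma applies to $Q_H$ as well, on taking $\rho=\pi$.

\begin{lemma}\label{proj}
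For bounded amenable subgroups as above, the following hold.
\begin{enumerate}
\item $P_H\xi$ is the only $H$-fixed point in the closed convex hull of $\rho(H)\xi$, and
\[
\|\xi-P_H\xi\|\leq\disp_H(\xi)\leq2\|\xi-P_H\xi\|.
\]
\item If $H'<H$, then $P_HP_{H'}=P_{H'}P_H=P_H$.
\item If $M$ normalizes $N$, then $P_N$ commutes with $\rho(M)$, and $P_NP_M=P_MP_N=P_{NM}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance of $\mu$, we have $\rho(h)P_H=P_H\rho(h)=P_H$ for $h\in H$. So $P_H\xi$ is fixed, and $P_H$ is constant on the closed convex hull of $\rho(H)\xi$. This gives (1) and (2). By (1), $\rho(g)P_N\rho(g)^{-1}=P_{gNg^{-1}}$. Hence $P_N$ commutes with $\rho(M)$, and therefore with $P_M$. The point $P_NP_M\xi$ is then fixed by $NM$, so it equals $P_{NM}\xi$ by (1).
\end{proof}

By (1), the restriction of $Q_H$ to a closed $\pi(H)$-invariant subspace $F$ depends only on the image of $H$ in the isometry group of $F$.

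\subsection{Steinberg groups over rings}\label{sec:steinberg}
For $n\geq3$ and any ring $R$, the group $\St_n(R)=\St_{A_{n-1}}(R)$ is generated by elements $x_{i,j}(p)$, where $1\leq i\neq j\leq n$ and $p\in R$. The relations say that $x_{i,j}(p)$ is additive in $p$, that $[x_{i,j}(p),x_{j,k}(q)]=x_{i,k}(pq)$ for $i\neq k$, and that $x_{i,j}(p)$ commutes with $x_{k,l}(q)$ if $j\neq k$ and $i\neq l$. For other $\Phi$ and commutative $R$, the group $\St_\Phi(R)$ is defined in the same way by the Chevalley commutator formula; see \cite{EJZK}. In all cases $\EL_\Phi(R)$ is a quotient of $\St_\Phi(R)$.

In rank $2$ we number the roots cyclically by $\Z/2\ell\Z$, where $\ell=3$ for $A_2$ and $\ell=4$ for $C_2$. We write $K_i=\{x_i(p):p\in R\}$ for the root subgroups.

For $A_2$, let $x_0,\dots,x_5$ be $x_{1,2},x_{1,3},x_{2,3},x_{2,1},x_{3,1},x_{3,2}$. Then $K_i$ commutes with $K_{i\pm1}$, and
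\begin{equation}\label{A2rel}
[x_{i-1}(p),x_{i+1}(q)]=\begin{cases}x_i(pq)& i\text{ odd},\\ x_i(-qp)& i\text{ even}.\end{cases}
\end{equation}

For $C_2$, let the long roots have even indices. Then
\begin{equation}\label{C2rel}
[x_0(p),x_3(q)]=x_1(\pm pq)\,x_2(\pm pq^2),\qquad [x_1(p),x_3(q)]=x_2(\pm2pq),
\end{equation}
and all other pairs among $K_0,\dots,K_3$ commute. A \emph{window} is a quadruple $(i,i+1,i+2,i+3)$ or $(i,i-1,i-2,i-3)$ with $i$ even. The same relations hold with any window in place of $(0,1,2,3)$. The signs will play no role.

Fix generators $t_1,\dots,t_m$ of $R$. Let $V_d$ be the additive group spanned by the products of at most $d$ generators, with $V_0=\Z\cdot1$. The products of elements of $V_a$ and $V_b$ span $V_{a+b}$. Put
\[
K_i(d)=\{x_i(p):p\in V_d\},\qquad Q_i(d)=Q_{K_i(d)},\qquad P_i(d)=P_{K_i(d)},
\]
the last when $K_i(d)$ is bounded. For $d\geq1$, let
\[
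D_i(d)=Q_i(d-1)-Q_i(d).
\]
This is a projection of norm at most $2$. On its range, $K_i(d-1)$ acts trivially and $Q_i(d)$ vanishes.

Call $(d_0,d_1,d_2)$ \emph{closed} (for $A_2$) if $d_1\geq d_0+d_2$. Call $(d_0,\dots,d_3)$ \emph{closed} (for $C_2$) if $d_1\geq d_0+d_3$ and $d_2\geq d_1+d_3$. For a closed tuple, $K_0(d_0)\cdots K_{\ell-2}(d_{\ell-2})$ is an abelian group normalized by $K_{\ell-1}(d_{\ell-1})$. Hence $U=K_0(d_0)\cdots K_{\ell-1}(d_{\ell-1})$ is a group. If its factors are bounded, Lemma \ref{proj} gives
\begin{equation}\label{swap}
P_0(d_0)\cdots P_{\ell-1}(d_{\ell-1})=P_U=P_{\ell-1}(d_{\ell-1})\cdots P_0(d_0).
\end{equation}
The same holds for any three consecutive roots of $A_2$ and for any window of $C_2$.

\subsection{Steinberg groups over the integers}
The groups in Theorem \ref{main} have property (T) by \cite{EJZ,EJZK}. We use this only to know that they are finitely generated and have finite Abelianization. The next lemma is a standard minimization argument in the spirit of Shalom \cite{Sha06}.

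\begin{lemma}\label{central}
Let $\Gamma$ be finitely generated with finite Abelianization, and let $Z<\Gamma$ be central. If $\Gamma/Z$ has property $\Fuc$, then so does $\Gamma$.
\end{lemma}

\begin{proof}
Suppose not, and fix a finite generating set $S$. By Gromov's rescaling argument \cite[Theorem 1.5]{Sta}, there is an action $\rho$ on a uniformly convex space $\B$ for which
\[
f(\xi)=\sum_{s\in S}\|\rho(s)\xi-\xi\|^2
\]
has positive infimum. After passing to an ultrapower based at a minimizing sequence, we may assume that the infimum is attained at a point $\xi$.

Let $z\in Z$ and $v=\rho(z)\xi-\xi$. The point $\xi+v$ also minimizes $f$. Strict convexity, applied at the midpoint $\xi+v/2$, gives $\rho(s)(\xi+v)-(\xi+v)=\rho(s)\xi-\xi$ for all $s\in S$. So $v$ is $\pi(\Gamma)$-invariant. There is a $\pi(\Gamma)$-equivariant projection $\Pi$ onto the invariant vectors \cite[Proposition 2.6]{BFGM}. The map $g\mapsto\Pi(\rho(g)\xi-\xi)$ is a homomorphism to a real vector space, hence is zero. Thus $v=0$.

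So $Z$ fixes a non-empty closed affine subspace, on which $\Gamma/Z$ acts and has a fixed point. This contradicts $\inf f>0$.
\end{proof}

\begin{proposition}\label{integers}
The groups $\St_{A_2}(\Z)$ and $\St_{C_2}(\Z)$ have property $\Fuc$.
\end{proposition}

\begin{proof}
By \cite[Theorem B]{dLdlS}, lattices in connected simple Lie groups with finite center and real rank $\geq2$ have property $\Fuc$. This applies to $\SL_3(\Z)$ and $\Sp_4(\Z)$, so by Lemma \ref{central} it suffices to check that the two Steinberg groups are central extensions of these.

The kernel of $\St_3(\Z)\to\SL_3(\Z)$ is central of order $2$ \cite[Theorem 10.1]{Mil}. By Behr \cite{Behr} (see also \cite[\S2.2]{Kassel}), the kernel of $\St_{C_2}(\Z)\to\Sp_4(\Z)$ is generated by $z=(x_0(1)x_4(-1)x_0(1))^4$. The group $\langle K_0,K_4\rangle$ normalizes $K_1K_2K_3$ and $K_5K_6K_7$. Both of these inject into $\Sp_4(\Z)$, so $z$ centralizes them. By \eqref{C2rel} they generate $\St_{C_2}(\Z)$, so $z$ is central.
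\end{proof}

\section{Actions of nilpotent groups on Banach spaces}\label{sec:nil}

This section concerns linear isometric representations only.

\subsection{Groups generated by a bi-additive map}
In the next proof, we play commuting projections against the type inequality, as Pisier does in \cite{Pis82}.

\begin{lemma}\label{bilinear}
Let $\B$ have type $\sigma>1$ with constant $T$. There is $C_0=C_0(\sigma,T)\geq2$ with the following property. Let $X,Y,Z$ be abelian groups, and let $\beta:X\times Y\to Z$ be a bi-additive map whose image generates $Z$. Assume that $\B$ is reflexive or that the three groups are finite. Then for every isometric representation $\pi$ of $Z$ on $\B$ and every $v\in\B$,
\[
\|v-Q_Zv\|\leq C_0\sup_{x\in X,\,y\in Y}\|\pi(\beta(x,y))v-v\|.
\]
\end{lemma}

\begin{proof}
Fix $k$ with $\tau(k)\leq1/4$. For $x\in X$, let $Q_x$ be the projection associated with the subgroup $\beta(x,Y)$. These projections commute. The subgroups $\beta(x,Y)$ and $\beta(x+x',Y)$ generate a group that contains $\beta(x',Y)$. Hence
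\begin{equation}\label{orth}
Q_xQ_{x+x'}=0\quad\text{on }\ker Q_{x'}.
\end{equation}
Let $\mu$ be an invariant mean on $X$, and define $Aw=\int Q_xw\,d\mu(x)$. The operator $A$ is a contraction and commutes with every $Q_x$.

Fix $x'\in X$ and $w\in\ker Q_{x'}$. We claim that $\|A^kw\|\leq\|w\|/2$. By invariance of $\mu$, we may replace $Q_x$ by $\frac12(Q_x+Q_{x+x'})$ in the definition of $A$. Therefore $A^kw$ is an iterated integral, over $x_1,\dots,x_k\in X$, of the vectors
\[
2^{-k}\sum_{\varepsilon\in\{0,1\}^k}S_\varepsilon w,\qquad\text{where } S_\varepsilon=\prod_{j=1}^kQ_{x_j+\varepsilon_jx'}.
\]
Fix $x_1,\dots,x_k$ and put $w_j=Q_{x_j}w-Q_{x_j+x'}w$. By \eqref{orth}, $S_\varepsilon w_j=(-1)^{\varepsilon_j}S_\varepsilon w$. Thus
\[
k\|S_\varepsilon w\|=\Big\|S_\varepsilon\sum_j(-1)^{\varepsilon_j}w_j\Big\|\leq\Big\|\sum_j(-1)^{\varepsilon_j}w_j\Big\|.
\]
Since $\|w_j\|\leq2\|w\|$, the average of $\|S_\varepsilon w\|$ over $\varepsilon$ is at most $2\tau(k)\|w\|\leq\|w\|/2$. This proves the claim.

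Let $\eta$ be the supremum in the statement. For each $x'$, the vector $v-Q_{x'}v$ lies in $\ker Q_{x'}$ and has norm at most $\eta$. As $A$ preserves $\ker Q_{x'}$, the claim gives
\begin{equation}\label{decay}
\|A^n(v-Q_{x'}v)\|\leq2^{-\lfloor n/k\rfloor}\eta.
\end{equation}
Integrating over $x'$, we get $\|A^nv-A^{n+1}v\|\leq2^{-\lfloor n/k\rfloor}\eta$. So $A^nv$ converges to a vector $v_\infty$ with $\|v-v_\infty\|\leq2k\eta$. By \eqref{decay}, $Q_{x'}v_\infty=v_\infty$ for all $x'$, so $v_\infty$ is $Z$-fixed. It also lies in the closed convex hull of $\pi(Z)v$, so it equals $Q_Zv$. Take $C_0=2k$.
\end{proof}

\subsection{Chains of subgroups}
From here until the end of \S\ref{sec:rel}, $\B$ is uniformly convex. We fix its constant $C_0$ and put
\[
r=\max\Big\{\frac12,\;1-\delta\Big(\frac1{4C_0}\Big)\Big\}<1.
\]
The factorization in the next lemma is a form of the one used in \cite{Laf09,OppSL,dLdlS}.

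\begin{lemma}\label{chain}
Let $\pi$ be an isometric representation of a nilpotent group on $\B$. Let $N_{j_0}\supseteq\dots\supseteq N_{j_1}$ and $M_{j_0}\subseteq\dots\subseteq M_{j_1}$ be subgroups that preserve a closed subspace $F$. Assume that:
\begin{enumerate}
\item[(a)] for $j_0<j\leq j_1$, the image of $M_{j-1}$ in the isometry group of $F$ normalizes the image of $N_j$;
\item[(b)] for $j_0\leq j\leq j_1$ and $v\in F$, we have $\|v\|\leq2C_0\big(\disp^\pi_{N_j}(v)+\disp^\pi_{M_j}(v)\big)$.
\end{enumerate}
Then $Q_{N_{j_0}}Q_{M_{j_1}}$ and $Q_{M_{j_1}}Q_{N_{j_0}}$ have norm at most $r^{j_1-j_0+1}$ on $F$.
\end{lemma}

\begin{proof}
All operators are restricted to $F$. Let $w$ be an $M_j$-fixed unit vector. By (b), some $h\in N_j$ satisfies $\|\pi(h)w-w\|\geq1/(4C_0)$. Hence
\[
\|Q_{N_j}w\|=\Big\|Q_{N_j}\frac{w+\pi(h)w}2\Big\|\leq r.
\]
It follows that $\|Q_{N_j}Q_{M_j}\|\leq r$. By (a), $Q_{N_j}$ commutes with $Q_{M_{j-1}}$, so for $j>j_0$,
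\[
Q_{N_{j_0}}Q_{M_j}=Q_{N_{j_0}}Q_{N_j}Q_{M_{j-1}}Q_{M_j}=\big(Q_{N_{j_0}}Q_{M_{j-1}}\big)\big(Q_{N_j}Q_{M_j}\big).
\]
The first bound follows by induction. The second is proved by reversing all products.
\end{proof}

\subsection{The estimates for $A_2$ and $C_2$}
Note that the next bound does not depend on the ring or on the number of its generators.

\begin{proposition}\label{A2estimate}
Let $R$ be a finitely generated ring and $\pi$ an isometric representation of $\St_{A_2}(R)$ on $\B$. For every $i$ and all integers $a,b\geq0$ and $c\geq1$,
\[
\|Q_{i-1}(a)D_i(c)Q_{i+1}(b)\|\leq2r^\kappa,\qquad\text{where }\kappa=\min\{a,b,c,a+b-c\}.
\]
The same bound holds for the product in reverse order.
\end{proposition}

\begin{proof}
We may assume that $\kappa\geq0$. The projection $D_i(c)$ commutes with $K_{i-1}$ and $K_{i+1}$. Let $F$ be its range. Put $j_0=\max\{0,c-a\}$ and $j_1=\min\{b,c\}$, so that $j_1-j_0=\kappa$. For $j_0\leq j\leq j_1$, let
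\[
N_j=K_{i-1}(c-j),\qquad M_j=K_{i+1}(j).
\]
By \eqref{A2rel}, $[N_j,M_{j-1}]\subseteq K_i(c-1)$, which acts trivially on $F$. This gives (a).

The commutator map $N_j\times M_j\to K_i(c)$ is bi-additive, and its image generates $K_i(c)$. A commutator moves $v$ by at most $2\disp^\pi_{N_j}(v)+2\disp^\pi_{M_j}(v)$. Since $Q_i(c)$ vanishes on $F$, Lemma \ref{bilinear} gives (b).

Finally, $N_{j_0}\subseteq K_{i-1}(a)$ and $M_{j_1}\subseteq K_{i+1}(b)$, so
\[
Q_{i-1}(a)D_i(c)Q_{i+1}(b)=Q_{i-1}(a)\,Q_{N_{j_0}}Q_{M_{j_1}}D_i(c)\,Q_{i+1}(b).
\]
Now apply Lemma \ref{chain}. The reverse product is handled in the same way.
\end{proof}

\begin{proposition}\label{C2estimate}
Let $R=\Z[t_1,\dots,t_m]$, and let $\pi$ be an isometric representation of $\St_{C_2}(R)$ on $\B$. For integers $a,b,c,e\geq1$, put
\begin{align*}
\kappa_1&=\min\{e,b,c-b\}-\max\{0,b-a\},\\
\kappa_2&=\min\Big\{e,\Big\lfloor\frac{c-m}2\Big\rfloor\Big\}-\max\Big\{0,\Big\lceil\frac{c-a}2\Big\rceil,c-b\Big\}.
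\end{align*}
Then
\begin{align}
\|Q_0(a)D_1(b)Q_2(c)Q_3(e)\|&\leq2r^{\kappa_1},\label{short}\\
\|Q_0(a)Q_1(b)D_2(c)Q_3(e)\|&\leq2(c+1)^mr^{\kappa_2}.\label{long}
\end{align}
The same bounds hold for the products in reverse order, and for every window.
\end{proposition}

\begin{proof}
In each case, let $j_1$ be the minimum and $j_0$ the maximum in the definition of the exponent. We may assume that $j_0\leq j_1$. In both cases we take $M_j=K_3(j)$, so that $M_{j_1}\subseteq K_3(e)$.

\emph{Proof of \eqref{short}.} Let $F$ be the range of the projection $D=D_1(b)Q_2(c)$. Since $b+j_1\leq c$, the group $M_{j_1}$ normalizes $K_1(b-1)K_2(c)$ and $K_1(b)K_2(c)$. Hence it commutes with $D$, and so does $K_0$. Put $N_j=K_0(b-j)$, so that $N_{j_0}\subseteq K_0(a)$.

For $p\in V_{b-j}$ and $q\in V_j$ we have $pq^2\in V_{b+j}\subseteq V_c$. So $[x_0(p),x_3(q)]$ acts on $F$ as $x_1(\pm pq)$. If $q\in V_{j-1}$, this action is trivial, which gives (a). Lemma \ref{bilinear}, applied to the map $(p,q)\mapsto x_1(pq)$ into $K_1(b)$, gives (b). The operator in \eqref{short} equals
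\[
Q_0(a)\,Q_{N_{j_0}}Q_{M_{j_1}}D\,Q_3(e),
\]
so Lemma \ref{chain} proves the bound.

\emph{Proof of \eqref{long}.} List the monomials of degree $c$ as $u_1,\dots,u_L$, where $L\leq(c+1)^m$. Let $Z_s=\{x_2(nu_s):n\in\Z\}$. Then
\[
D_2(c)=\sum_{s=1}^LD^{(s)},\qquad D^{(s)}=Q_2(c-1)\,Q_{Z_1}\cdots Q_{Z_{s-1}}(I-Q_{Z_s}).
\]
Each $D^{(s)}$ is a projection of norm at most $2$ that commutes with $K_0,\dots,K_3$. Fix $s$ and let $F$ be the range of $D^{(s)}$. Put
\[
N_j=K_0(c-2j)K_1(c-j),
\]
so that $N_{j_0}\subseteq K_0(a)K_1(b)$. By \eqref{C2rel}, $M_{j-1}$ normalizes $N_jK_2(c-1)$. As $K_2(c-1)$ acts trivially on $F$, this gives (a).

Since $j\leq(c-m)/2$, we can write $u_s=pq^2$ with monomials $p$ and $q$ of degrees $c-2j$ and $j$. For $n\in\Z$,
\[
x_2(\pm nu_s)=x_1(\pm npq)^{-1}[x_0(np),x_3(q)].
\]
Since $Q_{Z_s}$ vanishes on $F$, every $v\in F$ satisfies
\[
\|v\|\leq\disp^\pi_{Z_s}(v)\leq3\disp^\pi_{N_j}(v)+2\disp^\pi_{M_j}(v).
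\]
This gives (b), because $2C_0\geq3$. By Lemma \ref{chain}, $\|Q_0(a)Q_1(b)D^{(s)}Q_3(e)\|\leq2r^{\kappa_2}$. Summing over $s$ proves \eqref{long}.

Lemma \ref{chain} also covers the reverse products. We used only the relations \eqref{C2rel}, so the proof applies to every window.
\end{proof}

\section{Orbit growth of root subgroups}\label{sec:growth}

Let $\Phi$ be $A_2$ or $C_2$. Fix an affine isometric action $\rho$ of $\St_\Phi(R)$ on $\B$ and a point $\xi\in\B$. Write
\[
|g|=\|\rho(g)\xi-\xi\|,\qquad\Delta(d)=\max_i\disp_{K_i(d)}(\xi).
\]
Proposition \ref{integers} shows that $\Delta(0)<\infty$. Filtering by degree to prove a relative property goes back to Shalom \cite{Sha99} and Kassabov \cite{Kas}, who work with spectral measures. The next proof uses the projections $D_i(d)$ instead.

\begin{proposition}\label{growthA}
Let $\Phi=A_2$ and let $R$ be any finitely generated ring. Then $\Delta(d)<\infty$ for all $d$, and $\limsup_{d\to\infty}\Delta(d)^{1/d}\leq1$.
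\end{proposition}

\begin{proof}
Finiteness follows by induction from the identities
\begin{equation}\label{finite}
V_d=V_{d-1}+\sum_{l=1}^mt_lV_{d-1},\qquad x_{i,k}(t_lq)=[x_{i,j}(t_l),x_{j,k}(q)].
\end{equation}
So all the projections $P_i(d)$ are defined.

Fix $i$, and put $o_d=P_i(d)P_{i+1}(d)\xi$ and $u_d=\|\xi-o_d\|$. Since $K_i$ and $K_{i+1}$ commute, they both fix $o_d$ up to degree $d$. In particular, $\disp_{K_i(d)}(\xi)\leq2u_d$. We have
\[
o_{d-1}-o_d=Q_{i+1}(d-1)v+Q_i(d)v',
\]
where
\begin{align*}
v&=P_i(d-1)\xi-P_i(d)\xi=D_i(d)(\xi-o_d),\\
v'&=P_{i+1}(d-1)\xi-P_{i+1}(d)\xi=D_{i+1}(d)(\xi-o_d).
\end{align*}
Let $1\leq k\leq d$. Since $P_{i-1}(k)$ commutes with $P_i(d-1)$ and $P_i(d)$,
\[
v-Q_{i-1}(k)v=D_i(d)\big(\xi-P_{i-1}(k)\xi\big),
\]
and this vector has norm at most $2\Delta(k)$. By Proposition \ref{A2estimate},
\[
\|Q_{i+1}(d-1)Q_{i-1}(k)v\|=\|Q_{i+1}(d-1)D_i(d)Q_{i-1}(k)(\xi-o_d)\|\leq2r^{k-1}u_d.
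\]
Therefore $\|Q_{i+1}(d-1)v\|\leq2\Delta(k)+2r^{k-1}u_d$. The same argument, with $K_{i+2}(k)$ in place of $K_{i-1}(k)$, gives the same bound for $\|Q_i(d)v'\|$. We conclude that
\[
u_d\leq u_{d-1}+4\Delta(k)+4r^{k-1}u_d\qquad\text{for all }d\geq k.
\]
For each fixed $k$ with $4r^{k-1}<1$, this yields $\limsup_du_d^{1/d}\leq(1-4r^{k-1})^{-1}$. Now let $k\to\infty$.
\end{proof}

\begin{proposition}\label{growthC}
Let $\Phi=C_2$ and $R=\Z[t_1,\dots,t_m]$. Then $\Delta(d)$ is finite and is bounded by a polynomial in $d$.
\end{proposition}

\begin{proof}
For real $d\geq0$, let $L(d)$ be the supremum of $|x_i(nu)|$ over long roots $i$, integers $n$ and monomials $u$ of degree at most $d$. Define $S(d)$ in the same way for short roots. Then $\Delta(d)\leq(d+1)^m\max\{L(d),S(d)\}$. We apply \eqref{C2rel} in all windows.

The identity $x_2(\pm2nu)=[x_1(n),x_3(u)]$ and the finiteness of $S(0)$ show that $L(d)<\infty$. The identity $[x_0(nu),x_3(1)]=x_1(\pm nu)x_2(\pm nu)$ gives
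\[
S(d)\leq3L(d)+2S(0).
\]
Write a monomial $u$ of degree at most $d$ as $pq^2$ with $p$ square-free. Then $\deg p\leq m$ and $\deg q\leq\deg(pq)\leq(d+m)/2$. From $x_2(\pm nu)=x_1(\pm npq)^{-1}[x_0(np),x_3(q)]$ we get
\[
L(d)\leq2L(m)+3S\Big(\frac{d+m}2\Big)\leq9L\Big(\frac{d+m}2\Big)+2L(m)+6S(0).
\]
Hence $L(m+2^k)=O(9^k)$, so $L$ and $S$ grow polynomially.
\end{proof}

\section{Relative fixed point property}\label{sec:rel}

We now prove Theorem \ref{relative}. When $\Phi=C_2$, we may assume that $R=\Z[t_1,\dots,t_m]$, since a ring epimorphism induces an epimorphism of Steinberg groups that maps root subgroups onto root subgroups. We keep the notation of \S\ref{sec:growth}.

For $\mathbf d=(d_0,\dots,d_{2\ell-1})$, abbreviate $P_i=P_i(d_i)$ and define
\begin{align*}
W(\mathbf d)&=(P_0P_1\cdots P_{\ell-1})(P_\ell P_{\ell+1}\cdots P_{2\ell-1})\xi,\\
W'(\mathbf d)&=(P_{\ell-1}\cdots P_1P_0)(P_{2\ell-1}\cdots P_{\ell+1}P_\ell)\xi.
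\end{align*}
In each expression, adjacent factors belong to adjacent roots. By \eqref{swap}, $W(\mathbf d)=W'(\mathbf d)$ whenever both halves of $\mathbf d$ are closed.

\subsection{The cost of changing one parameter}

\begin{lemma}\label{move}
In $W$ or $W'$, change one parameter $d_i$ from $c-1$ to $c$, and assume that all parameters are at most $N$. Consider a block of $\ell$ consecutive factors that contains $P_i$. Replace $P_i$ by $D_i(c)$ and the other factors of the block by their linear parts, and let $B$ be the resulting operator. Then the change moves the point by at most $12\Delta(3N)\|B\|$.
\end{lemma}

\begin{proof}
The roots of the block are three consecutive roots of $A_2$, or a window of $C_2$ read in one of its two directions. Let $U$ be the group on these roots given by the closed tuple $(N,2N,N)$ or $(N,2N,3N,N)$. The point $o=P_U\xi$ is fixed by every factor of the block, both before and after the change, and $\|\xi-o\|\leq4\Delta(3N)$.

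Let $\eta$ be the image of $\xi$ under the factors to the right of the block. Each factor is a contraction that moves $\xi$ by at most $\Delta(N)$, so $\|\eta-\xi\|\leq8\Delta(N)$. The two images of $\eta$ under the block differ by $B(\eta-o)$. The factors to the left of the block do not increase this difference.
\end{proof}

\subsection{Convergence of the averages}
Let $\mathbf w=(w_0,\dots,w_{\ell-1})$ be $(1,2,1)$ for $A_2$ and $(2,4,7,2)$ for $C_2$. Put
\[
\mathbf d(n)=(n\mathbf w,n\mathbf w),\qquad\xi_n=W(\mathbf d(n)).
\]

\begin{proposition}\label{cauchy}
There is a constant $C$ such that, for all large $n$,
\[
\|\xi_{n+1}-\xi_n\|\leq Cn^{m+1}r^{n/2}\Delta(24n).
\]
\end{proposition}

\begin{proof}
We pass from $\mathbf d(n)$ to $\mathbf d(n+1)$ by the following steps, changing one parameter by $1$ at a time.
\begin{enumerate}
\item In $W$, raise $d_{\ell-1}$ from $w_{\ell-1}n$ to $2w_{\ell-1}n$.
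\item Raise $d_1,\dots,d_{\ell-2}$ to their values in $\mathbf d(n+1)$.
\item Lower $d_{\ell-1}$ to its value in $\mathbf d(n+1)$.
\item Pass from $W$ to $W'$, and raise $d_0$ to its value in $\mathbf d(n+1)$.
\item In $W'$, repeat (1)--(3) with all indices shifted by $\ell$.
\item Pass from $W'$ to $W$, and raise $d_\ell$ to its value in $\mathbf d(n+1)$.
\end{enumerate}
At the two passages between $W$ and $W'$, each half of $\mathbf d$ is a multiple of $\mathbf w$, possibly with its first entry decreased. Such tuples are closed, so the passages do not move the point.

The table lists the blocks that we use in steps (1)--(4), their parameters, and the resulting exponents in Propositions \ref{A2estimate} and \ref{C2estimate}. The entries are correct up to additive errors that are bounded independently of $n$.
\[
\begin{array}{c|c|c|l|l}
\Phi&\text{step}&\text{roots}&\text{parameters}&\text{exponent}\\ \hline
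A_2&(1),(3)&(1,2,3)&(2n,c,n),\ \ n\leq c\leq2n&\kappa=n\\
&(2)&(0,1,2)&(n,2n,2n)&\kappa=n\\
&(4)&(5,0,1)&(n,n,2n)&\kappa=n\\ \hline
C_2&(1),(3)&(4,3,2,1)&(2n,b,7n,4n),\ \ 2n\leq b\leq4n&\kappa_1\geq n\\
&(2)&(0,1,2,3)&(2n,4n,7n,4n)&\kappa_1=n,\ \kappa_2=n/2\\
&(4)&(2,1,0,7)&(7n,4n,2n,2n)&\kappa_2=n
\end{array}
\]
In the fourth row, for instance, $\kappa_1=\min\{6n-b,\,2n,\,9n-2b\}$. Each listed set of roots occurs as a block of consecutive factors, in $W$ for steps (1)--(3) and in $W'$ for step (4). Steps (5) and (6) use the same blocks shifted by $\ell$. These occur in $W'$ and $W$, respectively, and their parameters are the same up to bounded errors.

There are $O(n)$ changes in all, and all parameters stay below $8n$. By Lemma \ref{move}, each change moves the point by $O(n^mr^{n/2}\Delta(24n))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
By Propositions \ref{growthA} and \ref{growthC}, the bounds in Proposition \ref{cauchy} are summable. So $\xi_n$ converges. By \eqref{swap}, $\xi_n$ is fixed by $K_i(n)$ for $0\leq i<\ell$, so the limit is fixed by $K_0,\dots,K_{\ell-1}$. Shifting all indices by $\ell$ gives a point fixed by the remaining root subgroups.
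\end{proof}

\section{Banach fixed point properties for Steinberg groups and elementary Chevalley groups}\label{sec:main}

We use Oppenheim's synthesis theorem, which in type $A_n$ goes back to Mimura \cite{Mim}. The notions of a regular root system and of a strong grading are those of \cite{EJZK}.

\begin{theorem}[{\cite[Theorem 7.7]{Opp}}]\label{synthesis}
Let $\Gamma$ be a finitely generated group with finite Abelianization that is strongly graded by a regular root system $\Phi$, with root subgroups $K_\alpha$. If $(\Gamma,K_\alpha)$ has relative property $\Fuc$ for all $\alpha\in\Phi$, then $\Gamma$ has property $\Fuc$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Property $\Fuc$ passes to quotients, so it suffices to treat $\St_\Phi(R)$. If $R$ is commutative and $\Phi\neq C_2$, the statement is \cite[Theorem 1.1]{Opp}. The systems $A_n$ $(n\geq2)$ and $C_2$ are regular, and we apply Theorem \ref{synthesis} to them.

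The group $\St_{C_2}(R)$ is strongly graded by its root subgroups \cite[Proposition 7.7]{EJZK}, and the relative property is Theorem \ref{relative}.

For $A_n$ and any ring $R$, the grading is strong because $x_{i,k}(p)=[x_{i,j}(p),x_{j,k}(1)]$. Each root subgroup of $\St_{n+1}(R)$ is the image of a root subgroup of $\St_3(R)$ under a homomorphism $\St_3(R)\to\St_{n+1}(R)$. So the relative property again follows from Theorem \ref{relative}.
\end{proof}

\section{Spaces of non-trivial type}\label{sec:type}

Here we prove Theorem \ref{type}. As in \cite{EJZ,OppRob}, we generate the group by three abelian subgroups and show that the angles between them are almost right angles. The angle estimate comes from Lemma \ref{bilinear}.

Let $C_0=C_0(\sigma,T)$. Choose $k$ such that $\gamma=2C_0\tau(k)\leq1/128$, and let $n\geq n_0=3k$. Partition $\{1,\dots,n\}$ into sets $I_1,I_2,I_3$ of size at least $k$. With indices taken modulo $3$, define the abelian groups
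\[
G_a=\langle x_{i,j}(p):i\in I_a,\ j\in I_{a+1},\ p\in V_1\rangle.
\]
Since $1\in V_1$, commutators of their elements give all $x_{i,j}(p)$ with $p\in V_1$. So $G_1,G_2,G_3$ generate $\St_n(R)$. For $a\neq b$, the group $H_{ab}=\langle G_a,G_b\rangle$ is nilpotent.

Fix an affine isometric action of $\St_n(R)$ on $\B$. If $R$ has positive characteristic, the groups $H_{ab}$ are finite. Otherwise $\B$ is reflexive, and we claim that they are bounded. By \cite[Corollary 1.3]{Yao}, $\SL_3(\Z)$ has strong Banach property (T) for spaces of non-trivial type. By Lafforgue's argument \cite{Laf09}, it therefore has the fixed point property on these spaces. So does its finite extension $\St_3(\Z)$. Now \eqref{finite} shows that each group $x_{i,j}(V_d)$ is bounded, and $H_{ab}$ is a finite product of such groups. In both cases the averaging projections are defined.

\begin{lemma}\label{angle}
For $a\neq b$, we have $\|Q_{G_a}Q_{G_b}-Q_{H_{ab}}\|\leq\gamma$.
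\end{lemma}

\begin{proof}
We treat $(a,b)=(1,2)$. The other cases follow by permuting the blocks cyclically and by exchanging the roles of the two groups. For $\mathbf p\in V_1^{I_1}$, $\mathbf q\in V_1^{I_3}$ and $j\in I_2$, put
\[
g_j=\prod_{i\in I_1}x_{i,j}(p_i),\qquad h_j=\prod_{l\in I_3}x_{j,l}(q_l),\qquad z=\beta(\mathbf p,\mathbf q)=\prod_{i\in I_1,\,l\in I_3}x_{i,l}(p_iq_l).
\]
Then $[g_j,h_j]=z$ for every $j$, and $g_j$ commutes with $h_{j'}$ for $j\neq j'$. The map $\beta$ is bi-additive, and its values generate the central subgroup $Z=[G_1,G_2]$ of $H_{12}$.

Number $k$ of the elements of $I_2$ as $1,\dots,k$. For $\varepsilon\in\{0,1\}^k$, let $h^\varepsilon=\prod_jh_j^{\varepsilon_j}$. Let $v$ be a $\pi(G_2)$-fixed vector, and put $w=Q_{G_1}v$. Then $Q_{G_1}\pi(h^\varepsilon g_j)v=\pi(z)^{-\varepsilon_j}w$, so
\[
\frac k2\big(w-\pi(z)^{-1}w\big)=2^{-k}\sum_\varepsilon Q_{G_1}\pi(h^\varepsilon)\sum_{j=1}^k(-1)^{\varepsilon_j}\pi(g_j)v.
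\]
The type inequality gives $\|\pi(z)w-w\|\leq2\tau(k)\|v\|$. By Lemma \ref{bilinear}, $\|w-Q_Zw\|\leq\gamma\|v\|$. Now take $v=Q_{G_2}v'$ for an arbitrary $v'$, and use $Q_ZQ_{G_1}Q_{G_2}=Q_{H_{12}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{type}]
Write $P_a=P_{G_a}$ and $e(\zeta)=\max_a\|\zeta-P_a\zeta\|$. Let $a\neq b$ and $o=P_{H_{ab}}\zeta$. By Lemma \ref{angle}, $\|P_aP_b\zeta-o\|\leq\gamma\|\zeta-o\|$. Since $\|\zeta-P_aP_b\zeta\|\leq2e(\zeta)$, it follows that $\|\zeta-o\|\leq4e(\zeta)$. Therefore
\[
\|P_aP_b\zeta-P_bP_a\zeta\|\leq8\gamma e(\zeta).
\]
Also, $e(P_a\zeta)\leq3e(\zeta)$. So the point $\zeta'=P_1P_2P_3\zeta$ is within $24\gamma e(\zeta)$ of $P_2P_1P_3\zeta$, and within $32\gamma e(\zeta)$ of $P_3P_1P_2\zeta$. Hence $e(\zeta')\leq64\gamma e(\zeta)\leq e(\zeta)/2$, while $\|\zeta'-\zeta\|\leq3e(\zeta)$. The iterates $(P_1P_2P_3)^j\zeta$ therefore converge to a point fixed by $G_1$, $G_2$ and $G_3$.
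\end{proof}

\section{Super-expanders}\label{sec:exp}

Following Mendel and Naor \cite{MN}, consider a family of finite graphs of bounded degree whose sizes tend to infinity. It is a \emph{super-expander family} if, for each uniformly convex $\B$, there is $C$ such that
\[
\frac1{|V|^2}\sum_{u,v\in V}\|f(u)-f(v)\|^2\leq\frac C{|V|}\sum_{u\sim v}\|f(u)-f(v)\|^2
\]
for every graph in the family, with vertex set $V$, and every $f:V\to\B$. The passage through bounded products in the proof below is that of \cite{Kas,KLN}.

\begin{proof}[Proof of Theorem \ref{expanders}]
Let $\Lambda=\St_3(\Z\langle t_1,t_2,t_3\rangle)\times\St_{C_2}(\Z[t])$, with a finite symmetric generating set $S$. By Theorem \ref{main}, both factors have property $\Fuc$, and hence so does $\Lambda$. The ring $M_k(\F_q)$ is generated by a scalar, a diagonal matrix unit and a cyclic permutation matrix. So $\SL_{3k}(\F_q)=\EL_3(M_k(\F_q))$ is a quotient of $\Lambda$ for all $k$ and $q$, and so is $\Sp_4(\F_q)$.

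Let $\B$ be uniformly convex. Let $\B'$ be the $\ell^2$-sum of the spaces $\ell^2(G;\B)$ over the countably many homomorphisms $\phi:\Lambda\to G$ to finite groups, with $\Lambda$ acting by translations. This space is uniformly convex \cite{Day}. By \cite[Theorem 1.3]{BFGM}, property $(F_{\B'})$ implies that the quotient of $\B'$ by its invariant vectors has no almost invariant vectors. Thus there is $C$ such that, for all $\phi$ and all $f\in\ell^2(G;\B)$,
\[
\max_{g\in\phi(\Lambda)}\|gf-f\|\leq C\max_{s\in\phi(S)}\|sf-f\|.
\]
Suppose that $G=\phi_1(\Lambda)\cdots\phi_N(\Lambda)$, and let $S_G=\bigcup_i\phi_i(S)$. Then every $g\in G$ satisfies $\|gf-f\|\leq CN\max_{s\in S_G}\|sf-f\|$. Squaring and averaging over $g$ gives the required inequality for the Cayley graph of $(G,S_G)$. It remains to find such decompositions with $N$ bounded.

For $n\geq4$, Gaussian elimination reduces any element of $\SL_n(\F_q)$ to one of $\SL_{n-1}(\F_q)$ by four multiplications by elements of the groups $\{I+\sum_{i<n}a_ie_{i,n}\}$ and $\{I+\sum_{i<n}a_ie_{n,i}\}$. Each of these groups lies in a product of two copies of $\SL_{n-1}(\F_q)$. Using this at most twice, we see that for $n\geq3$ the group $\SL_n(\F_q)$ is a product of at most $81$ copies of $\SL_{3\lfloor n/3\rfloor}(\F_q)$.

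For simple groups we use the Liebeck--Nikolov--Shalev conjecture, proved in \cite{GLPS,Lif}: a non-abelian finite simple group $G$ is a product of $O(\log|G|/\log|H|)$ conjugates of any non-trivial subgroup $H$. We may ignore finitely many groups. A classical group of rank $k\geq3$ has a Levi subgroup of type $A_{k-1}$. The groups of types $A_2$, $G_2$, ${}^3D_4$, $F_4$, ${}^2E_6$, $E_6$, $E_7$ and $E_8$ over $\F_q$ contain a central quotient of $\SL_3(\F_q)$. Those of types $C_2$, ${}^2A_3$, ${}^2A_4$ and ${}^2F_4$ contain a central quotient of $\Sp_4(\F_q)$; see \cite{Mal} for the last case. In every case, this gives a subgroup $H<G$ that is a quotient of $\Lambda$, with $\log|G|/\log|H|$ bounded.
\end{proof}

\end{document}
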